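\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\pr}{\operatorname{pr}}
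\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\otm}{\otimes_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Unique Cartan decomposition for nonsingular Bernoulli actions]{Unique Cartan decomposition for nonsingular Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the crossed product of a free ergodic nonsingular Bernoulli action of an arbitrary countable group is either amenable or has a unique Cartan subalgebra, up to unitary conjugacy. This is the type III form of Popa's conjecture on Bernoulli shifts, whose measure preserving form was proved by Zhao. We deduce it from a trichotomy for all free ergodic nonsingular actions of a group with a $1$-cocycle $b$ into a multiple of the regular representation: the action is amenable, or it is induced from a subgroup on which $b$ is bounded, or its crossed product has a unique Cartan subalgebra. The group need not be weakly amenable and need not split.
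\end{abstract}

\maketitle

\section{Introduction and main results}

Every free ergodic nonsingular action $\Gamma \actson (X,\mu)$ of a countable group gives rise to a factor $M = \rL^\infty(X) \rtimes \Gamma$ in which $\rL^\infty(X)$ is a \emph{Cartan subalgebra}: it is maximal abelian, it is the range of a faithful normal conditional expectation, and its normalizer generates $M$. By \cite{FM77}, the inclusion $\rL^\infty(X) \subset M$ carries the same information as the orbit equivalence relation. So if all Cartan subalgebras of $M$ are unitarily conjugate, the factor $M$ alone determines the action up to orbit equivalence.

For probability measure preserving (pmp) actions, the first uniqueness theorem of this kind is due to Ozawa and Popa \cite{OP07} and concerns profinite actions of free groups. Popa and Vaes \cite{PV11,PV12} treated arbitrary pmp actions of nonelementary hyperbolic groups and of weakly amenable groups with positive first $\ell^2$-Betti number. Large classes of amalgamated free products followed in \cite{Io12}. Popa conjectured that for Bernoulli shifts, nonamenability of the group is the only hypothesis needed (see \cite[Problem III]{Io18}). This was recently proved by Zhao \cite{Zh26}.

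Less is known for nonsingular actions, where $M$ is typically of type III. Houdayer and Vaes \cite{HV12} proved uniqueness for nonamenable actions of weakly amenable bi-exact groups, and this was extended to locally compact groups in \cite{BDV17}. Amalgamated free products were treated in \cite{BHR12,Va13}. All these results require weak amenability or a splitting of the group.

We consider \emph{nonsingular Bernoulli actions}
$$\Gamma \actson (X,\mu) = \prod_{h \in \Gamma} (X_0,\mu_h) \; , \qquad (g \cdot x)_h = x_{g^{-1}h} \; ,$$
where the $\mu_h$ are probability measures on a standard Borel space $X_0$ and the class of $\mu$ is assumed to be invariant. Their ergodicity and type were studied in \cite{VW17,BKV19,BV20}, and families of their crossed products were distinguished in \cite{VV22}. Our main result settles the uniqueness problem for all of them.

\begin{letterthm}\label{thmA}
Let $\Gamma \actson (X,\mu)$ be a nonsingular Bernoulli action of \emph{any} countable group. Let $Y \subset X$ be a non-negligible invariant subset on which the action is free and ergodic, for instance $Y = X$. Then either $\rL^\infty(Y) \rtimes \Gamma$ is amenable, or $\rL^\infty(Y)$ is its unique Cartan subalgebra up to unitary conjugacy.
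\end{letterthm}

In particular, if such an action is nonamenable, then every free ergodic nonsingular action with an isomorphic crossed product is orbit equivalent to it. Theorem \ref{thmA} applies to the nonamenable type III$_1$ Bernoulli actions of \cite[Theorem 5.1]{VW17}. These exist for instance for the finitely generated residually finite torsion groups of \cite{LO11}, which do not split.

The argument of \cite{Zh26} uses the invariance of the product measure throughout. We do not adapt it. Instead we use the obstruction to invariance, which by Kakutani's theorem \cite{Ka48} is a $1$-cocycle into a multiple of the regular representation. We prove that any such cocycle forces uniqueness of the Cartan subalgebra, with two natural exceptions. Recall that $\Gamma \actson X$ is \emph{induced} from a subgroup $\Lambda < \Gamma$ if there is a measurable equivariant map $X \to \Gamma/\Lambda$. We allow $\Lambda = \Gamma$.

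\begin{letterthm}\label{thmB}
Let $\Gamma$ be any countable group and $b$ a $1$-cocycle of $\Gamma$ into a multiple of the regular representation. Let $\Gamma \actson (X,\mu)$ be any free ergodic nonsingular action and put $M = \rL^\infty(X) \rtimes \Gamma$. Then at least one of the following holds.
\begin{itemize}
\item The factor $M$ is amenable.
\item The action is induced from a subgroup on which $b$ is bounded.
\item Every Cartan subalgebra of $M$ is unitarily conjugate to $\rL^\infty(X)$.
\end{itemize}
\end{letterthm}

The first alternative is needed already for $\Gamma = \Z$. To see that the second is needed, take $\Lambda = \Z^2 \rtimes \mathrm{SL}_2(\Z)$, which by \cite{OP08} has a free ergodic pmp action whose crossed product has two nonconjugate Cartan subalgebras. Induce this action to $\Gamma = \Lambda * \Z$, which has an unbounded cocycle into $\ell^2(\Gamma)$ that vanishes on $\Lambda$. For a Bernoulli action, the second alternative leads to a pmp Bernoulli shift of the subgroup. This is the only place where we apply Zhao's theorem.

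A nonsingular action is \emph{weakly mixing} if its product with every ergodic pmp action is ergodic.

\begin{lettercor}\label{corC}
Let $\Gamma \actson (X,\mu)$ be a free ergodic nonamenable nonsingular action. In each of the following cases, $\rL^\infty(X) \rtimes \Gamma$ has a unique Cartan subalgebra up to unitary conjugacy.
\begin{enumerate}
\item The group $\Gamma$ has a proper $1$-cocycle into a multiple of the regular representation.
\item We have $\beta_1^{(2)}(\Gamma) > 0$ and the action is not induced from a subgroup of infinite index. The latter holds if the action is weakly mixing, or if it is pmp.
\end{enumerate}
\end{lettercor}

For pmp actions, (2) is the theorem of \cite{PV11} on groups with positive first $\ell^2$-Betti number, without the weak amenability assumption.

The proof of Theorem \ref{thmB} depends on whether $X$ admits an equivariant map to the affine Hilbert space defined by $b$. If it does, we show with random partitions of that space that one of the first two alternatives holds (Proposition \ref{prop.affine}). If it does not, we pass to a finite corner of the continuous core, as in \cite{HV12}. There we prove that a second Cartan subalgebra satisfies the relative weak compactness property of \cite{PV11}, using $b$ in place of weak amenability (Lemma \ref{lem.compact}). The arguments of \cite{OP07,PV11,Pe06} then give a contradiction.

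Two ideas in the proof of Lemma \ref{lem.compact} come from earlier work. In \cite[Sections 3 and 4]{Zh26}, Zhao splits a deformation bimodule according to its spectral type over the second Cartan subalgebra, and controls the singular part by showing that an independent variable has a small compression by a small projection. We use the same principle for the deformation defined by $b$. We obtain the compression estimate in operator norm, from a free dilation in the spirit of Dabrowski \cite{Da10} and Dabrowski--Ioana \cite{DI12}. We construct the dilation that we need directly.

\section{Preliminaries}

Measure spaces are standard and free means essentially free. A free nonsingular action $\Gamma \actson X$ is \emph{amenable} if its crossed product is amenable. By \cite{Zi77,AR00}, this holds whenever there are measurable maps $p_n : X \to \Prob(\Gamma)$ such that $\|g \cdot p_n(x) - p_n(g \cdot x)\|_1 \to 0$ in measure, for every $g \in \Gamma$.

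\subsection{Cocycles}

Throughout, $\cH = \ell^2_\R(\Gamma \times I)$, where $I$ is countable, and $\lambda$ is the representation on $\cH$ by left translation of the first variable. We fix a map $b : \Gamma \to \cH$ with $b(gh) = b(g) + \lambda_g b(h)$. Taking real and imaginary parts, every cocycle in Theorem \ref{thmB} is of this form. The formula $g \cdot y = \lambda_g y + b(g)$ defines an affine isometric action on $\cH$. A subgroup has a fixed point if and only if $b$ is bounded on it. Note that $\|b(g^{-1}h)\| = \|b(h) - b(g)\|$. For nonzero $y \in \cH$, we define $\pr(y) \in \Prob(\Gamma)$ by
$$\pr(y)(h) = \|y\|^{-2} \sum_{\iota \in I} y(h,\iota)^2 \; .$$
Then $\pr(\lambda_g y) = g \cdot \pr(y)$.

Given a nonsingular action $\Gamma \actson Z$, we say that $b$ is \emph{trivial over} $Z$ if there is a measurable map $F : Z \to \cH$ with $F(g \cdot z) = g \cdot F(z)$ almost everywhere. We say that $b$ is \emph{nowhere trivial} over $Z$ if it is not trivial over any non-negligible invariant subset. The next lemma rests on the classical fact that bounded cocycles are coboundaries (cf.\ \cite{MS80}).

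\begin{lem}\label{lem.far}
Let $\Gamma \actson (Z,m)$ be a free measure preserving action over which $b$ is nowhere trivial. Let $U \subset Z$ have finite measure and let $R > 0$.
\begin{enumerate}
\item There is a measure preserving bijection of $U$ of the form $z \mapsto g(z) \cdot z$, with $\|b(g(z))\| > R$ almost everywhere.
\item If the sets $V_j \subset U$ satisfy $m(V_j \cap gV_j) \to 0$ whenever $\|b(g)\| > R$, then $m(V_j) \to 0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a maximal family of pairs $(E_k,g_k)$ such that $m(E_k) > 0$, $\|b(g_k)\| > R$ and all the sets $E_k$, $g_kE_k$ are disjoint subsets of $U$. Let $V \subset U$ be the complement of their union. By freeness and maximality, $V \cap gV$ is negligible whenever $\|b(g)\| > R$. So for a.e.\ $z \in \Gamma V$, the set $D(z) = \{b(g) \mid z \in gV\}$ is nonempty and has diameter at most $R$. Also, $D(h \cdot z) = h \cdot D(z)$. The circumcenter of $D(z)$ therefore defines a measurable equivariant map $\Gamma V \to \cH$. Hence $V$ is negligible, and we take the involution that equals $g_k$ on $E_k$.

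(2) Fix $n$ and $\eps > 0$. Apply (1) successively with larger and larger constants. We find bijections $\psi_k(z) = g_k(z) \cdot z$ of $U$, $1 \leq k \leq n$, and a subset $U_0 \subset U$ with $m(U \setminus U_0) < \eps$, such that on $U_0$ the $g_k$ take finitely many values and $\|b(g_l(z))\| > \|b(g_k(z))\| + R$ for $l > k$. Then $\|b(g_l(z) g_k(z)^{-1})\| > R$ for $z \in U_0$ and $l \neq k$. So the pairwise intersections of the $n$ sets $U_0 \cap \psi_k^{-1}(V_j)$ have measure tending to $0$ as $j \to \infty$. It follows that $\limsup_j m(V_j) \leq \eps + m(U)/n$.
\end{proof}

\subsection{The Gaussian deformation}\label{sec.gauss}

Equip $\Omega = \R^{\Gamma \times I}$ with the standard Gaussian measure and the shift action of $\Gamma$. For $y \in \cH$, let $\gamma(y)$ be the corresponding Gaussian variable, of variance $\|y\|^2$. Put $G = \rL^\infty(\Omega) \rtimes \Gamma$, with canonical unitaries $(v_g)$, and let $Q = \rL(\Gamma) \subset G$. Define a one-parameter group of trace preserving automorphisms $\alpha_s$ of $G$, equal to the identity on $\rL^\infty(\Omega)$, by
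$$\alpha_s(v_g) = \exp\bigl(\ri s \gamma(b(g))\bigr) \, v_g \; .$$
We have
$$E_Q(\alpha_s(v_g)) = \vphi_s(g) \, v_g \; , \quad\text{where}\quad \vphi_s(g) = \exp(-s^2 \|b(g)\|^2/2) \; .$$
The representation of $\Gamma$ on $\rL^2(\Omega) \ominus \mathbb{C}$ is a sum of symmetric powers of $\lambda$, so it is contained in a multiple of the regular representation. Therefore the $Q$-$Q$-bimodule $\rL^2(G) \ominus \rL^2(Q)$ embeds into a multiple of the coarse bimodule $\ell^2(\Gamma) \ot \ell^2(\Gamma)$.

\subsection{Cartan subalgebras and the continuous core}

Let $\Gamma \actson (X,\mu)$ be free, ergodic and nonsingular, and put $M = \rL^\infty(X) \rtimes \Gamma$. The Maharam extension $\Gamma \actson X \times \R$ is free, preserves a $\sigma$-finite measure and commutes with the translations of $\R$. Its crossed product $\mathrm{c}(M)$ is the continuous core of $M$. The dual action of $\R$ is ergodic on the center of $\mathrm{c}(M)$. So by Takesaki duality, if $M$ is nonamenable, then $\mathrm{c}(M)$ has no nonzero amenable direct summand.

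For $x$ in a crossed product with canonical unitaries $(u_g)$ and canonical expectation $E$, we write $x_g = E(xu_g^*)u_g$. We use the following results of Houdayer and Vaes, which build on Popa's intertwining theory \cite{Po01,Po03}.

\begin{prop}[\cite{HV12}]\label{prop.core}
Let $A \subset M$ be a Cartan subalgebra.
\begin{enumerate}
\item If there is a nonzero partial isometry $v \in M$ with $v^*v \in A$, $vv^* \in \rL^\infty(X)$ and $vAv^* = \rL^\infty(X) vv^*$, then $A$ is unitarily conjugate to $\rL^\infty(X)$.
\item If $A$ is not unitarily conjugate to $\rL^\infty(X)$, there exist a nonzero finite trace projection $q \in \rL^\infty(X \times \R)$, a regular abelian von Neumann subalgebra $\cA \subset q \, \mathrm{c}(M) \, q$ and unitaries $a_n \in \cA$ such that $\|(a_n)_g\|_2 \to 0$ for all $g \in \Gamma$.
\end{enumerate}
\end{prop}

Statement (1) is part of \cite[Theorem 2.5]{HV12}. Statement (2) is established in the proof of \cite[Theorem A]{HV12} without any assumption on $\Gamma$, as follows. By \cite[Theorems 2.3 and 2.5]{HV12}, there is a net of unitaries $d_j \in A$ whose Fourier coefficients tend to $0$ $*$-strongly. The core $\mathrm{c}(A)$ is abelian and regular in $\mathrm{c}(M)$ and contains a nonzero finite trace projection $p$. By \cite[Lemma 2.1]{HV12}, we have $p = v^*v$ with $q = vv^* \in \rL^\infty(X \times \R)$. The algebra $\cA = v \, \mathrm{c}(A) \, v^*$ is regular by \cite[Lemma 3.5]{Po03}. By \cite[Lemma 3.2]{HV12}, the $a_n$ can be chosen among the $v d_j v^*$.

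\section{Quasi-invariant measures on the affine space}

In this section we deal with the actions over which $b$ is trivial.

\begin{prop}\label{prop.affine}
Let $\Gamma \actson (X,\mu)$ be a free ergodic nonsingular action over which $b$ is trivial. Then the action is amenable, or it is induced from a subgroup on which $b$ is bounded.
\end{prop}

\begin{proof}
Let $F : X \to \cH$ be equivariant. The probability measure $\nu = F_*\mu$ (we take $\mu(X) = 1$) is quasi-invariant and ergodic. If $\nu$ has an atom $y$, it is concentrated on the orbit of $y$, and the action is induced from the stabilizer of $y$.

Assume that $\nu$ is nonatomic. We construct a measurable family of probability measures $m_n(y) \ll \nu$, defined for $\nu$-a.e.\ $y \in \cH$, such that
\begin{equation}\label{eq.mn}
\|g_* m_n(y) - m_n(g \cdot y)\| \to 0 \quad\text{in $\nu$-measure, for all $g \in \Gamma$.}
\end{equation}
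This suffices. Indeed, $m_n(y)$ does not charge $y$, so we can put $p_n(y) = \int \pr(y'-y) \, \rd m_n(y)(y')$. By \eqref{eq.mn}, the maps $p_n \circ F$ show that $\Gamma \actson X$ is amenable.

Let $t$ be uniformly distributed in $\R/2\pi\Z$ and independent of $\gamma$. Choose a jointly measurable version of the random field
$$h(y) = \sign \cos(\gamma(y) + t) \; , \quad y \in \cH \; .$$
It has the following two properties.
\begin{enumerate}
\item[(a)] By the Fourier expansion of $\sign \cos$, the correlation
$$\bE\bigl(h(y)h(y')\bigr) = \sum_{j \geq 1 \text{ odd}} \frac{8}{\pi^2 j^2} \exp\bigl(-j^2 \|y-y'\|^2/2\bigr)$$
is a strictly decreasing function of $\|y-y'\|$.
\item[(b)] Given $g \in \Gamma$, put $\gamma' = \gamma \circ \lambda_g^{-1}$ and $t' = t - \gamma'(b(g))$. Then $(\gamma',t')$ has the same law as $(\gamma,t)$, and the corresponding field satisfies $h'(g \cdot y) = h(y)$ almost surely, for each $y$.
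\end{enumerate}
Take independent copies $h_1,h_2,\ldots$ of $h$. Let $\cP_n$ be the random finite partition of $\cH$ generated by $h_1,\ldots,h_n$, and let $\cP_n(y)$ be the cell containing $y$. By (a), the law of large numbers and Fubini's theorem, the following holds almost surely: for $\nu$-a.e.\ $y$, the sequence $(h_k(y))_k$ determines the distances from $y$ to the points of a fixed countable dense set. So almost surely, the partitions $\cP_n$ generate the Borel $\sigma$-algebra modulo $\nu$-null sets.

For a probability measure $\rho \sim \nu$ and $\nu$-a.e.\ $y$, define
$$m_n^\rho(y) = \bE \, \rho\bigl(\, \cdot \mid \cP_n(y)\bigr) \; .$$
By (b), we have $g_* m_n^\nu(y) = m_n^{g_*\nu}(g \cdot y)$ almost everywhere. Put $f = \rd\rho/\rd\nu$ and $f_n = E_\nu(f \mid \cP_n)$. Then
$$\bigl\| \rho(\, \cdot \mid \cP_n(y)) - \nu(\, \cdot \mid \cP_n(y)) \bigr\| = f_n(y)^{-1} \, E_\nu\bigl(|f-f_n| \,\big|\, \cP_n\bigr)(y) \; .$$
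Almost surely, $f_n \to f$ in $\rL^1(\nu)$ by the martingale convergence theorem. Since $f > 0$, the right hand side then tends to $0$ in $\nu$-measure. It is bounded by $2$, so $\|m_n^\rho(y) - m_n^\nu(y)\| \to 0$ in $\nu$-measure. Taking $\rho = g_*\nu$, we get \eqref{eq.mn} for $m_n = m_n^\nu$.
\end{proof}

\section{A free dilation}

We need a version of the Gaussian deformation whose first order term is free from $Q$. For derivations into the coarse bimodule, such dilations were obtained in \cite{Da10} by free stochastic calculus, and applied to Cartan subalgebras in \cite{DI12}. Here we chain many small Gaussian steps by amalgamated free products.

\begin{prop}\label{prop.dilation}
For every $t > 0$, there exist a tracial von Neumann algebra $(N,\tau)$ with separable predual containing $(Q,\tau)$, a unitary representation $(w_g)$ of $\Gamma$ in $N$, and a free semicircular family $(S_\iota)_{\iota \in I}$ of variance one in $N$, free from $Q$, such that
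$$\tau(w_g v_g^*) = \vphi_t(g) \quad\text{and}\quad \tau(v_h S_\iota v_h^* \, w_g v_g^*) = \ri t \sqrt{2/\pi} \; \theta(t,g,h) \; b(g)(h,\iota)$$
for all $g,h \in \Gamma$ and $\iota \in I$, where $\vphi_t(g) \vphi_t(h) \vphi_t(g^{-1}h) \leq \theta(t,g,h) \leq 1$.
\end{prop}

\begin{proof}
Let $s_\iota \in \rL^\infty(\Omega)$ be the sign of the coordinate $(e,\iota)$. Then $E_Q(s_\iota) = 0$ and $E_Q(s_\iota a s_{\iota'}) = \delta_{\iota,\iota'} \tau(a)$ for all $a \in Q$.

Fix $n$ and put $\eps = t/\sqrt{n}$. Start with $N_0 = Q_0 = Q$ and $w_g^{(0)} = v_g$. For $1 \leq k \leq n$, let $G_k$ be a copy of $G$ in which $v_g$ is identified with $w_g^{(k-1)}$, and put $N_k = N_{k-1} *_{Q_{k-1}} G_k$. Let $w_g^{(k)}$, $Q_k$ and $s_{k,\iota}$ be the copies in $G_k$ of $\alpha_\eps(v_g)$, $\alpha_\eps(Q)$ and $s_\iota$. On $G_k$, the expectation $E_{N_{k-1}}$ equals $E_{Q_{k-1}}$. By freeness with amalgamation,
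\begin{equation}\label{eq.amalg}
E_{N_{k-1}}(s_{k,\iota} \, a \, x) = E_{Q_{k-1}}\bigl(s_{k,\iota} \, E_{Q_{k-1}}(a) \, x\bigr) \quad\text{for all } a \in N_{k-1}, \; x \in G_k \; .
\end{equation}
In particular, for all $a \in N_{k-1}$,
\begin{equation}\label{eq.mart}
E_{N_{k-1}}(s_{k,\iota}) = 0 \quad\text{and}\quad E_{N_{k-1}}(s_{k,\iota} \, a \, s_{k,\iota'}) = \delta_{\iota,\iota'} \tau(a) \; .
\end{equation}
Put $S^{(n)}_\iota = n^{-1/2} \sum_{k=1}^n s_{k,\iota}$. By the noncommutative Burkholder--Gundy inequality \cite{PX97}, a sum of at most $n$ martingale differences of norm at most $1$ has $\rL^p$-norm at most $C_p \sqrt{n}$, for $2 \leq p < \infty$.

\smallskip
\emph{The limit distribution.} We claim that the joint moments of $Q$ and the $S^{(n)}_\iota$ converge to those of $Q$ and a free semicircular family that is free from $Q$. We use Lindeberg's replacement method. Freely adjoin to $N_n$ a free semicircular family $(\sigma_{k,\iota})$ of variance one. Fix $k$, let $\cA_k$ be generated by $N_{k-1}$ and the $\sigma_{l,\iota}$ with $l > k$, and put
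$$R_\iota = n^{-1/2} \Bigl( \sum_{l<k} s_{l,\iota} + \sum_{l>k} \sigma_{l,\iota} \Bigr) \in \cA_k \; .$$
Both families $x_\iota = s_{k,\iota}$ and $x_\iota = \sigma_{k,\iota}$ satisfy
\begin{equation}\label{eq.two}
E_{\cA_k}(x_\iota) = 0 \quad\text{and}\quad E_{\cA_k}(x_\iota a x_{\iota'}) = \delta_{\iota,\iota'} \tau(a) \quad\text{for all } a \in \cA_k \; .
\end{equation}
For $\sigma_{k,\iota}$, this follows from freeness. For $s_{k,\iota}$ and $a \in N_{k-1}$, it is \eqref{eq.mart}. It remains to take for $a$ a reduced word involving the $\sigma_{l,\iota}$. Then $s_{k,\iota} a s_{k,\iota'}$ is a reduced word whose first letter lies in $N_k \ominus N_{k-1}$, and both sides are zero.

Evaluate a fixed monomial with coefficients in $Q$ at the variables $R_\iota + n^{-1/2} x_\iota$, take the trace and expand. By \eqref{eq.two}, the terms of degree at most two in the $x_\iota$ are the same for both families. The other terms are $O(n^{-3/2})$, uniformly in $k$, by H\"older's inequality and the bound on $\|R_\iota\|_p$. Replacing $s_{k,\iota}$ by $\sigma_{k,\iota}$ for $k = n,\ldots,1$ thus changes the moment by $O(n^{-1/2})$. This proves the claim.

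\smallskip
\emph{The correlations.} We have $E_{N_{k-1}}(w_g^{(k)}) = \vphi_\eps(g) w_g^{(k-1)}$. It follows that $\tau(w_g^{(n)} v_g^*) = \vphi_\eps(g)^n = \vphi_t(g)$ and that $E_{Q_k}(v_h) = \vphi_\eps(h)^k w_h^{(k)}$. Using \eqref{eq.amalg}, we get
\begin{align*}
\tau(v_h s_{k,\iota} v_h^* \, w_g^{(n)} v_g^*) &= \vphi_\eps(g)^{n-k} \, \tau(s_{k,\iota} \, v_h^* \, w_g^{(k)} \, v_{g^{-1}h}) \\
&= \theta_k \, \tau\bigl(v_h s_\iota v_h^* \, \exp(\ri \eps \gamma(b(g)))\bigr) \\
&= \theta_k \, \bigl( \ri \eps \sqrt{2/\pi} \; b(g)(h,\iota) + O(\eps^3) \bigr) \; ,
\end{align*}
where $\theta_k = \vphi_\eps(g)^{n-k} \bigl(\vphi_\eps(h) \vphi_\eps(g^{-1}h)\bigr)^{k-1}$ lies between $\vphi_t(g)\vphi_t(h)\vphi_t(g^{-1}h)$ and $1$. We sum over $k$ and divide by $\sqrt{n}$. As $n \to \infty$, this gives the required formula, with $\theta(t,g,h)$ the limit of the averages of the $\theta_k$.

Finally, let $f(x) = \max(-3,\min(3,x))$. By the claim, $\|f(S^{(n)}_\iota) - S^{(n)}_\iota\|_p \to 0$ for all $p < \infty$. In the tracial ultraproduct of the algebras $N_n$, put $S_\iota = (f(S_\iota^{(n)}))_n$ and $w_g = (w_g^{(n)})_n$. We let $N$ be generated by these elements and $Q$.
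\end{proof}

For finitely supported $y \in \cH$, put $S(y) = \sum_{h,\iota} y(h,\iota) \, v_h S_\iota v_h^*$. The C$^*$-algebra generated by $Q$ and the $S_\iota$ has a faithful representation on a full Fock space in which
\begin{equation}\label{eq.fock}
S_\iota = \ell_\iota + \ell_\iota^* \; , \quad\text{with}\quad \ell_\iota^* a \ell_{\iota'} = \delta_{\iota,\iota'} \tau(a) \;\;\text{for all } a \in Q \; ,
\end{equation}
see \cite{Sh99}. In particular, $\|S(y)\| \leq 2\|y\|$. Fix $g$ with $b(g) \neq 0$ and take a finitely supported unit vector $y_g$ close to $b(g)/\|b(g)\|$. Since $\sqrt{2/\pi} > 1/2$, Proposition \ref{prop.dilation} gives
\begin{equation}\label{eq.corr}
|\tau(S(y_g) \, w_g v_g^*)| \geq t \, \|b(g)\|/2 \quad\text{for all sufficiently small } t \; .
\end{equation}

Let $C$ be a unital C$^*$-algebra, acting on its universal Hilbert space $K$. Let $\sigma$ be the representation of $C \otm Q$ on $K \ot \ell^2(\Gamma)$. It generates $C^{**} \ovt Q$. Every representation $\rho$ of $C \otm Q$ splits uniquely into a part that extends normally to $C^{**} \ovt Q$ and a part that is disjoint from $\sigma$. We call the projection $P$ onto the first part the \emph{regular projection} of $\rho$. It lies in the center of $\rho(C \otm Q)''$. For every automorphism $\theta$ of $C$, we have $\sigma \circ (\theta \ot \id) \cong \sigma$. So by uniqueness, $P$ commutes with every unitary that implements $\theta \ot \id$ in the representation $\rho$.

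\begin{lem}\label{lem.compress}
Let $\rho$ be a unital representation of $C \otm N$ and let $P$ be the regular projection of its restriction to $C \otm Q$. Then $(1-P) \, \rho(1 \ot S(y)) \, (1-P) = 0$ for all finitely supported $y \in \cH$.
\end{lem}

\begin{proof}
Since $P$ commutes with $\rho(1 \ot v_h)$, it suffices to consider $S_\iota$. By disjointness and the Kaplansky density theorem, there is a net $0 \leq x_j \leq 1$ in $C \otm Q$ such that $\rho(x_j)(1-P) \to 1-P$ and $\sigma(x_j) \to 0$ strongly. Then $(\id \ot \tau)(x_j) \to 0$ weakly in the Banach space $C$. Passing to convex combinations, we may assume that this convergence is in norm. By \eqref{eq.fock},
$$\|x_j (1 \ot S_\iota) x_j\| \leq 2 \, \|x_j (1 \ot \ell_\iota)\| = 2 \, \|(\id \ot \tau)(x_j^2)\|^{1/2} \to 0 \; .$$
Apply $\rho$, compress by $1-P$ and take the limit.
\end{proof}

\section{Proof of Theorem \ref{thmB} and Corollary \ref{corC}}

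We first prove a theorem about measure preserving actions, which we then apply to the Maharam extension.

\begin{theo}\label{thm.key}
Let $\Gamma \actson (Z,m)$ be a free action preserving a $\sigma$-finite measure, over which $b$ is nowhere trivial. Let $U \subset Z$ with $m(U) = 1$, and put $q = \one_U$ and $M = q(\rL^\infty(Z) \rtimes \Gamma)q$. Assume that $A \subset M$ is a regular abelian von Neumann subalgebra containing unitaries $a_n$ with $\|(a_n)_g\|_2 \to 0$ for all $g \in \Gamma$. Then $M$ has a nonzero amenable direct summand.
\end{theo}

We keep this notation until the theorem is proved. Put $B = \rL^\infty(U)$, which is maximal abelian in $M$, and let $\cG$ be the normalizer of $A$ in $M$. Every unitary representation $(w_g)$ of $\Gamma$ in a tracial von Neumann algebra $N$ defines a trace preserving embedding
$$\Delta_w : M \to M \ovt N : \Delta_w(x) = \sum_g x_g \ot w_g \; .$$
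For the representation $(v_g)$, we obtain the dual coaction $\Delta : M \to M \ovt Q$.

Put $C = M \otm A$ and $\kappa(a) = 1 \ot a$ for $a \in A$. Let $\cD$ be the largest direct summand of $C^{**}$ in which the representation of $M = M \ot 1$ is normal. We regard $M$ and $\kappa(A)$ as commuting subalgebras of $\cD$. For $u \in \cG$, the automorphism $\theta_u = \id \ot \Ad u$ of $C$ extends to an automorphism of $\cD$ that fixes $M$ pointwise.

\begin{lem}\label{lem.compact}
There exist normal positive functionals $\omega_j$ on $\cD \ovt Q$ and projections $p_j \in B$ with $\tau(p_j) \to 1$, such that
\begin{enumerate}
\item $\omega_j(\Delta(x)) = \tau(xp_j)$ for all $x \in M$;
\item $\omega_j\bigl(|\Delta(a) - \kappa(a) \ot 1|^2\bigr) \to 0$ for all $a \in A$;
\item $\|\omega_j \circ \Ad \Delta(u) \circ (\theta_u \ot \id) - \omega_j\| \to 0$ for all $u \in \cG$.
\end{enumerate}
\end{lem}

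\begin{proof}
Fix $t > 0$ and take $N$, $w$ and $(S_\iota)$ as in Proposition \ref{prop.dilation}. View $H = \rL^2(M \ovt N)$ as an $M$-$M$-bimodule, with left action given by $\Delta$ and right action given by $\Delta_w$. Since $A$ is abelian, hence nuclear, the formula
$$\rho(x \ot a \ot c) \, \xi = (x \ot c) \, \xi \, \Delta_w(a) \qquad (x \in M, \; a \in A, \; c \in N)$$
defines a representation of $C \otm N$ on $H$. Let $P$ be the regular projection of its restriction to $C \otm Q$. Then $P$ commutes with the left action of $M \ovt Q$. For $u \in \cG$, right multiplication by $\Delta_w(u)^*$ implements $\theta_u \ot \id$, and therefore commutes with $P$. Since $\cG$ generates $M$, we conclude that $P$ is $M$-$M$-bimodular.

The $B$-central vectors in $H$ form the subspace $\rL^2(B) \ot \rL^2(N) = \rL^2(U,\rL^2(N))$. So $r_t = P(1)$ is a measurable function from $U$ to $\rL^2(N)$.

Fix $g \in \Gamma$ and a subset $E \subset U \cap gU$. Consider the partial isometry $x = \one_E u_g \in M$ and the vectors
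$$\xi = \one_E \ot 1 \quad\text{and}\quad \xi' = \Delta(x) \Delta_w(x)^* = \one_E \ot v_g w_g^* \; .$$
By bimodularity,
\begin{equation}\label{eq.P}
(P\xi)(z) = \one_E(z) \, r_t(z) \quad\text{and}\quad (P\xi')(z) = \one_E(z) \, v_g \, r_t(g^{-1} \cdot z) \, w_g^* \; .
\end{equation}
We have $\|\xi' - \xi\|^2 = 2(1-\vphi_t(g)) \, m(E) \leq t^2 \|b(g)\|^2 \, m(E)$. Since $E$ is arbitrary,
\begin{equation}\label{eq.upper}
\|v_g \, r_t(g^{-1} \cdot z) \, w_g^* - r_t(z)\|_2 \leq t \, \|b(g)\| \quad\text{for a.e.\ } z \in U \cap gU \; .
\end{equation}

We claim that $t^{-1} \|r_t(z)\|_2 \to \infty$ in measure as $t \to 0$. Fix $L > 0$ and put $V_t = \{z \in U \mid \|r_t(z)\|_2 \leq Lt\}$. Take $g$ with $\|b(g)\| > 8L$ and let $E = V_t \cap gV_t$. Put $T = 1 \ot S(y_g)$, acting on $H$ by left multiplication. We have $\|T\| \leq 2$, and $(1-P)T(1-P) = 0$ by Lemma \ref{lem.compress}. Using \eqref{eq.P}, we find that
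\begin{align*}
|\tau(S(y_g) \, w_g v_g^*)| \; m(E) = |\langle T\xi,\xi' \rangle| &\leq 2 \, m(E)^{1/2} \bigl( \|P\xi\| + \|P\xi'\| \bigr) \\
&\leq 4Lt \, m(E) \; .
\end{align*}
By \eqref{eq.corr}, it follows that $m(V_t \cap gV_t) = 0$ for all sufficiently small $t$. Lemma \ref{lem.far}(2) then implies that $m(V_t) \to 0$. This proves the claim.

Let $p_t \in B$ be the indicator function of the set where $r_t \neq 0$. Put $\zeta_t(z) = r_t(z)/\|r_t(z)\|_2$ on this set, and $\zeta_t(z) = 0$ elsewhere. Since $P$ commutes with $B$, we have $\zeta_t \in PH$. By the claim, $\tau(p_t) \to 1$. For all $x \in M$,
\begin{equation}\label{eq.marg}
\langle \Delta(x) \zeta_t,\zeta_t \rangle = \langle \zeta_t \Delta_w(x),\zeta_t \rangle = \tau(xp_t) \; .
\end{equation}
If $z \in U \cap gU$ and $r_t(z) \neq 0$, then \eqref{eq.upper} gives
$$\|v_g \, \zeta_t(g^{-1} \cdot z) \, w_g^* - \zeta_t(z)\|_2 \leq \frac{2t \, \|b(g)\|}{\|r_t(z)\|_2} \; .$$
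By the claim, the right hand side tends to $0$ in measure. So
\begin{equation}\label{eq.central}
\lim_{t \to 0} \|\Delta(x) \zeta_t - \zeta_t \Delta_w(x)\| = 0
\end{equation}
whenever $x = \one_E u_g$ with $E \subset U \cap gU$. These elements span a $\|\cdot\|_2$-dense subspace of $M$. Hence, by \eqref{eq.marg}, the limit \eqref{eq.central} holds for all $x \in M$.

On $PH$, the representation of $C \otm Q$ extends normally to $C^{**} \ovt Q$. It is normal on $M$, so it factors through $\cD \ovt Q$. Take $t_j \to 0$, put $p_j = p_{t_j}$ and let $\omega_j$ be the vector functional of $\zeta_{t_j}$ on $\cD \ovt Q$. Then (1) is \eqref{eq.marg}, and (2) is \eqref{eq.central} for $x = a$. The unitary $\xi \mapsto \Delta(u) \xi \Delta_w(u)^*$ implements $\Ad \Delta(u) \circ (\theta_u \ot \id)$ on $PH$. So (3) follows from \eqref{eq.central} for $x = u$.
\end{proof}

Given Lemma \ref{lem.compact}, we follow the method of \cite{OP07,PV11}. The last step is a mixing argument as in \cite{Pe06}.

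\begin{proof}[Proof of Theorem \ref{thm.key}]
Assume that $M$ has no nonzero amenable direct summand. The Hilbert space $\rL^2(\cD) \ot \rL^2(G)$ is the standard form of $\cD \ovt G$, and thus a bimodule over $M \ovt G$. Let $e$ be the projection onto $\rL^2(\cD) \ot \rL^2(Q)$, and let $\eta_j$ be the vector in the positive cone of this subspace that represents $\omega_j$. Let $\Theta_u$ be the canonical implementation of $\theta_u$ on $\rL^2(\cD)$. It commutes with the left and right actions of $M$. The unitaries
$$W_u \xi = \Delta(u) \, \bigl((\Theta_u \ot 1)\xi\bigr) \, \Delta(u)^* \qquad (u \in \cG)$$
commute with $e$. By Lemma \ref{lem.compact} and the Powers--St{\o}rmer inequality,
\begin{equation}\label{eq.eta}
\|W_u \eta_j - \eta_j\| \to 0 \quad\text{and}\quad \|\Delta(a)\eta_j - (\kappa(a) \ot 1)\eta_j\| \to 0
\end{equation}
for all $u \in \cG$ and $a \in A$.

Put $\Delta_s = (\id \ot \alpha_s) \circ \Delta$ and $d_s(x) = \|\Delta_s(x) - \Delta(x)\|_2$. For each $x \in M$, we have $d_s(x) \to 0$ as $s \to 0$. Put $\eta_j^s = (1 \ot \alpha_s)\eta_j$ and $E = \id \ot E_Q$. Note that $E \circ \Delta_{\pm s} = \Delta \circ \Phi_s$, where $\Phi_s(x) = \sum_g \vphi_s(g) x_g$ is completely positive and trace preserving. Therefore $E(|\Delta(x) - \Delta_{-s}(x)|^2) = \Delta(y)$ for a positive element $y \in M$ with $\tau(y) = d_s(x)^2$. So $\|(\Delta_s(x) - \Delta(x))\eta_j^s\|^2 = \tau(yp_j)$ and
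\begin{equation}\label{eq.ds}
\lim_j \|(\Delta_s(x) - \Delta(x))\eta_j^s\| = d_s(x) \; .
\end{equation}
Since $\eta_j^s$ is fixed by the modular conjugation, the same holds for right multiplication. Together with \eqref{eq.eta}, this gives
\begin{equation}\label{eq.almost}
\limsup_j \|W_u \eta_j^s - \eta_j^s\| \leq 2 \, d_s(u) \quad\text{for all } u \in \cG \; .
\end{equation}
Also, for positive $x \in M$,
\begin{equation}\label{eq.subtr}
\langle \Delta(x)\eta_j^s,\eta_j^s \rangle = \tau(\Phi_s(x) p_j) \leq \tau(x) \; .
\end{equation}

\smallskip
\emph{Step 1. The quantity $\delta(s) = \limsup_j \|(1-e)\eta_j^s\|$ tends to $0$ as $s \to 0$.}

Assume the contrary. By \eqref{eq.almost} and \eqref{eq.subtr}, we can choose among the vectors $(1-e)\eta_j^s$ a bounded net $(\psi_l)$ such that $\inf_l \|\psi_l\| > 0$, $\|W_u \psi_l - \psi_l\| \to 0$ for all $u \in \cG$, and $\langle \Delta(x)\psi_l,\psi_l \rangle \leq \tau(x)$ for all $x \geq 0$. By Section \ref{sec.gauss}, we may view the $\psi_l$ as vectors in a multiple of $\rL^2(\cD) \ot \ell^2(\Gamma) \ot \ell^2(\Gamma)$. On this space, the left action of $M \ovt Q$ extends to a normal representation of $M \ovt \rB(\ell^2(\Gamma))$ that commutes with the right action and with the $\Theta_u$.

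Let $\Psi$ be a weak$^*$ limit point of the vector functionals of the $\psi_l$ on $M \ovt \rB(\ell^2(\Gamma))$. Then $\Psi$ is nonzero, positive and $\Delta(\cG)$-central, and $\Psi \circ \Delta \leq \tau$. The span of $\cG$ is $\|\cdot\|_2$-dense in $M$. So by the Cauchy--Schwarz inequality, $\Psi$ is $\Delta(M)$-central.

Put $W = \sum_g u_g \ot e_{gg}$, where $(e_{gh})$ are the matrix units of $\rB(\ell^2(\Gamma))$. The algebra $W (\rL^\infty(Z) \ovt \rB(\ell^2(\Gamma))) W^*$ is of type I and contains $\rL^\infty(Z) \ot 1$ and all $u_g \ot v_g$. Its corner $\cW$ under $q \ot 1$ is thus injective and satisfies $\Delta(M) \subset \cW \subset M \ovt \rB(\ell^2(\Gamma))$. Compose $\Psi$ with a conditional expectation of $\rB(\rL^2(M) \ot \ell^2(\Gamma))$ onto $\cW$. We obtain a nonzero positive $\Delta(M)$-central functional whose restriction to $\Delta(M)$ is normal. By \cite{Co76}, $M$ has a nonzero amenable direct summand, contrary to our assumption.

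\smallskip
\emph{Step 2. There is an $s > 0$ such that $d_s(a) \leq 1/4$ for all $a \in \cU(A)$.}

Write $\eta_j = \sum_g \eta_{j,g} \ot v_g$. Then
\begin{align*}
\|\eta_j^s - \eta_j\|^2 &= 2 \sum_g (1-\vphi_s(g)) \|\eta_{j,g}\|^2 \\
&\leq 2 \sum_g (1-\vphi_s(g)^2) \|\eta_{j,g}\|^2 = 2 \, \|(1-e)\eta_j^s\|^2 \; .
\end{align*}
Fix $a \in \cU(A)$. Applying $1 \ot \alpha_s$ to the second limit in \eqref{eq.eta}, we get $\|\Delta_s(a)\eta_j^s - (\kappa(a) \ot 1)\eta_j^s\| \to 0$. By \eqref{eq.eta} again,
$$\limsup_j \|(\kappa(a) \ot 1)\eta_j^s - \Delta(a)\eta_j^s\| \leq 2 \limsup_j \|\eta_j^s - \eta_j\| \leq 2\sqrt{2} \, \delta(s) \; .$$
So $d_s(a) \leq 2\sqrt{2} \, \delta(s)$ by \eqref{eq.ds}, and Step 1 applies.

\smallskip
\emph{Step 3. We have $\Delta(A)' \cap (M \ovt G) \subset M \ovt Q$.}

Consider vectors $\xi = x \ot \delta_h \ot \delta_k$ and $\xi' = x' \ot \delta_{h'} \ot \delta_{k'}$ in $\rL^2(M) \ot \ell^2(\Gamma) \ot \ell^2(\Gamma)$, with $x,x' \in M$. Then
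$$|\langle \Delta(a_n) \, \xi \, \Delta(a_n)^*,\xi' \rangle| \leq \|(a_n)_{h'h^{-1}}\|_2 \, \|x\| \, \|x'\|_2 \to 0 \; .$$
By Section \ref{sec.gauss}, conjugation by $\Delta(a_n)$ therefore tends weakly to zero on $\rL^2(M \ovt G) \ominus \rL^2(M \ovt Q)$. If $y$ commutes with $\Delta(A)$, so does $y - E(y)$, and hence $y = E(y)$.

\smallskip
\emph{End of the proof.} Take $s$ as in Step 2. Let $c \in M \ovt G$ be the element of minimal $2$-norm in the closed convex hull of $\{\Delta_s(a)\Delta(a)^* \mid a \in \cU(A)\}$. Then $\|c\| \leq 1$, $\|c-1\|_2 \leq 1/4$ and $\Delta_s(a) c = c \Delta(a)$ for all $a \in A$. For $u \in \cG$, the element $c^* \Delta_s(u) c \, \Delta(u)^*$ commutes with $\Delta(A)$. By Step 3, $c^* \Delta_s(u) c \in M \ovt Q$. Since the span of $\cG$ is weakly dense, $c^* \Delta_s(x) c \in M \ovt Q$ for all $x \in M$. Hence, for every unitary $x \in M$,
$$\sum_g (1-\vphi_s(g)^2) \|x_g\|_2^2 = \|\Delta_s(x) - E(\Delta_s(x))\|_2^2 \leq 1/4 \; .$$
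Let $x$ be the unitary that implements the bijection of Lemma \ref{lem.far}(1). The left hand side is then at least $1 - \exp(-s^2R^2)$. For large $R$, this is a contradiction.
\end{proof}

To return from the Maharam extension to $X$, we need one more lemma.

\begin{lem}\label{lem.descend}
Let $\Gamma \actson X$ be a free ergodic nonamenable nonsingular action. If $b$ is not trivial over $X$, then $b$ is nowhere trivial over the Maharam extension $X \times \R$.
\end{lem}

\begin{proof}
Let $F$ and $F'$ be equivariant maps from an invariant subset of $X \times \R$ to $\cH$. On the invariant set where they differ, $\pr(F-F')$ is an equivariant map to $\Prob(\Gamma)$, so the action on that set is amenable. The core has no nonzero amenable direct summand. Hence $F = F'$ almost everywhere.

It follows that, up to null sets, there is a largest invariant set $Z' \subset X \times \R$ over which $b$ is trivial, and that the equivariant map $F : Z' \to \cH$ is unique. The translations of $\R$ commute with $\Gamma$, so they preserve $Z'$ and $F$. Thus $Z' = X' \times \R$ for an invariant set $X' \subset X$, and $F$ descends to an equivariant map on $X'$. By ergodicity and our assumption, $X'$ is negligible.
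\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume that the first two alternatives fail. By Proposition \ref{prop.affine}, $b$ is not trivial over $X$. By Lemma \ref{lem.descend}, $b$ is nowhere trivial over $Z = X \times \R$. Suppose that $M$ has a Cartan subalgebra that is not unitarily conjugate to $\rL^\infty(X)$. Take $q$, $\cA$ and $(a_n)$ as in Proposition \ref{prop.core}(2), and rescale the invariant measure on $Z$ so that $q$ has trace one. By Theorem \ref{thm.key}, $q \, \mathrm{c}(M) \, q$ has a nonzero amenable direct summand. Then so does $\mathrm{c}(M)$, which contradicts the nonamenability of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
(1) A proper cocycle is bounded only on finite subgroups, and an action induced from a finite subgroup is amenable. So Theorem \ref{thmB} applies.

(2) Since $\beta_1^{(2)}(\Gamma) > 0$, there is an unbounded cocycle $b : \Gamma \to \ell^2(\Gamma)$, see \cite{PT11}. Every subgroup on which $b$ is bounded has infinite index, so Theorem \ref{thmB} applies again.

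Finally, suppose that $p : X \to \Gamma/\Lambda$ is equivariant and that $\Lambda$ has infinite index. Then $X$ has no invariant probability measure in the class of $\mu$. Moreover, the uniform product measure on $\{0,1\}^{\Gamma/\Lambda}$ is invariant and ergodic, while $(x,y) \mapsto y_{p(x)}$ is a nonconstant invariant function on $X \times \{0,1\}^{\Gamma/\Lambda}$. So the action is not weakly mixing.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

We use Zhao's result in the following form.

\begin{theo}[{\cite[Main Theorem]{Zh26}}]\label{thm.zhao}
Let $\Lambda$ be a nonamenable countable group and $(X_1,\nu_1)$ a nontrivial standard probability space. Then the crossed product of the Bernoulli shift $\Lambda \actson (X_1,\nu_1)^\Lambda$ has a unique Cartan subalgebra up to unitary conjugacy.
\end{theo}

\begin{proof}[Proof of Theorem \ref{thmA}]
Assume that $M = \rL^\infty(Y) \rtimes \Gamma$ is nonamenable. By nonsingularity, all $\mu_h$ are equivalent. Put $K = \rL^2_\R(X_0,\mu_e)$ and $\xi_h = (\rd\mu_h/\rd\mu_e)^{1/2} \in K$. By Kakutani's criterion \cite{Ka48}, the formula
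$$b(g)(h) = \xi_{g^{-1}h} - \xi_h$$
defines a $1$-cocycle $b : \Gamma \to \ell^2(\Gamma,K)$. We apply Theorem \ref{thmB} to $\Gamma \actson Y$. It remains to treat the case where this action is induced from a subgroup $\Lambda$ on which $b$ is bounded.

Let $Y' \subset Y$ be the fiber over the coset $\Lambda$, and put $M_0 = \rL^\infty(Y') \rtimes \Lambda$. Then $M \cong M_0 \ovt \rB(\ell^2(\Gamma/\Lambda))$. So $\Lambda \actson Y'$ is free, ergodic and nonamenable. In particular, $\Lambda$ is nonamenable.

We identify $\Lambda \actson Y'$ with a pmp Bernoulli shift, arguing as in \cite[Theorem 3.1]{VW17}. Since $\Lambda$ has a fixed point for the affine action, there are $\zeta_h \in K$ with
$$\zeta_{lh} = \zeta_h \;\;\text{for all } l \in \Lambda, h \in \Gamma \; , \quad\text{and}\quad \sum_{h \in \Gamma} \|\zeta_h - \xi_h\|^2 < \infty \; .$$
As $\Lambda$ is infinite, $\zeta_h$ is the limit of $\xi_{lh}$ when $l \to \infty$ in $\Lambda$. So $\zeta_h$ is a nonnegative unit vector and $\nu_h = \zeta_h^2 \, \mu_e$ is a probability measure. Choose Borel sets $C_h = \{\zeta_h > 0\}$ depending only on the coset $\Lambda h$. Put $X' = \prod_h C_h$ and $\nu = \prod_h \nu_h$. We have
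$$\sum_h \mu_h(X_0 \setminus C_h) \leq \sum_h \|\zeta_h - \xi_h\|^2 < \infty \; .$$
So $\mu(X') > 0$, and the set $D(x) = \{h \mid x_h \notin C_h\}$ is finite for a.e.\ $x$. The measure $\nu_h$ is equivalent to $\mu_h(\, \cdot \mid C_h)$, and their Hellinger affinity is at least $1 - \frac{1}{2}\|\zeta_h - \xi_h\|^2$. By Kakutani's theorem, $\nu$ is equivalent to $\mu|_{X'}$. If $T$ is a transversal for $\Lambda \backslash \Gamma$, then $\Lambda \actson (X',\nu)$ is the Bernoulli shift with base $\prod_{h \in T}(X_0,\nu_h)$. In particular, it is ergodic.

On $X \setminus X'$, the finite set $D(x)$ is nonempty and depends $\Lambda$-equivariantly on $x$. Pushing its uniform measure forward under the map $\Gamma = \Lambda T \to \Lambda$, we get an equivariant map $X \setminus X' \to \Prob(\Lambda)$. Since $\Lambda \actson Y'$ is ergodic and nonamenable, it follows that $Y' \subset X'$, up to a null set. By ergodicity of $X'$, we get $Y' = X'$. The base is nontrivial because the action is free. So Theorem \ref{thm.zhao} applies to $M_0$.

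Let $A \subset M$ be a Cartan subalgebra. The factor $M$ is of type II, and the density of a faithful normal state that factors through the expectation onto $A$ is affiliated with $A' \cap M = A$. So the trace of $M$ is semifinite on $A$. Since $A$ is diffuse, it contains a projection with the same trace as $p = \one_{Y'}$. After a unitary conjugacy, we may assume that $p \in A$. Then $Ap$ is a Cartan subalgebra of $pMp = M_0$, and is therefore unitarily conjugate to $\rL^\infty(Y')$ inside $M_0$. By Proposition \ref{prop.core}(1), $A$ is unitarily conjugate to $\rL^\infty(Y)$.
\end{proof}

\end{document}
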